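\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Monodromy of curves cut out by vector bundles]{Monodromy and vanishing cycles for curves cut out by vector bundles on simply connected varieties}
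\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the mapping class group monodromy of the curves cut out by a vector bundle of rank $n-1$ on a simply connected projective $n$-fold. It is the $r$-spin mapping class group of the maximal root of the adjoint bundle if $n\ge4$ and the bundle is $2$-jet ample, which is the best possible order, or if $n=3$ and the bundle is $3$-jet ample. On surfaces we treat every very ample line bundle with at least $16$ sections, the only exceptions being scrolls and conic bundles.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\ge2$ with $\pi_1(X)=1$, and let $\cE$ be an ample vector bundle of rank $n-1$ on $X$. Put $V=H^0(X;\cE)$. The sections transverse to zero form an open subset of $\P V$, which carries a family of smooth connected curves. We study the {\em topological monodromy group}
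\[
\Gamma=\Gamma_\cE\le\Mod(C)
\]
of this family, where $C$ is one of the curves and $\Mod(C)$ is its mapping class group.

By adjunction, $\omega_C$ is the restriction of $\omega_X\otimes\det\cE$. When $C$ has genus $g\ge2$, let $r$ be the largest order of a root of this line bundle. The root restricts to an $r$-spin structure $\phi$ on $C$, and $\Gamma$ lies in its stabilizer $\Mod(C)[\phi]$. Banerjee and Salter \cite{BS25} proved that equality holds when $n=2$ and $\cE$ is the product of a $6$-jet ample and a very ample line bundle. We extend their theorem to every dimension, with much less positivity.

\begin{maintheorem}\label{thm:A}
Let $X$ be a simply connected smooth projective variety of dimension $n\ge3$, and let $\cE$ be a vector bundle of rank $n-1$. Suppose that $\cE$ is $2$-jet ample if $n\ge4$, and $3$-jet ample if $n=3$. Then
\[
\Gamma_\cE=\Mod(C)[\phi].
\]
\end{maintheorem}

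On surfaces the same method needs no hypothesis on higher jets.

\begin{maintheorem}\label{thm:B}
Let $L$ be a very ample line bundle with $h^0(L)\ge16$ on a simply connected smooth projective surface $X$. Then one of the following holds.
\begin{enumerate}
\item $X$ is fibered by lines, and $C\cong\P^1$.
\item $X$ is fibered by conics, $C$ is hyperelliptic, and $\Gamma_L$ is the centralizer of the hyperelliptic involution.
\item $\Gamma_L=\Mod(C)[\phi]$.
\end{enumerate}
\end{maintheorem}

\begin{remark}[Jet ampleness and sharpness]
The bundle $\cE$ is {\em $k$-jet ample} if $V\to\bigoplus_i\cE/\fm_{x_i}^{k_i}\cE$ is onto whenever the points $x_i$ are distinct and $\sum k_i=k+1$. For $n\ge4$ the order $2$ in Theorem \ref{thm:A} cannot be lowered. On $\P^{n-1}\times\P^1$, the bundle $\cO(2,m)\oplus\cO(1,1)^{n-2}$ is $1$-jet ample, and for large $m$ its curves are hyperelliptic of large genus. Its monodromy group then has infinite index.
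\end{remark}

\begin{remark}[What remains open]
One would like to know that $\Gamma_\cE=\Mod(C)[\phi]$ for every $1$-jet ample $\cE$ whose curves are not hyperelliptic. We do not prove this. In particular, our theorems leave open the $2$-jet ample bundles on threefolds, and the surfaces with $h^0(L)\le15$. We do not expect $16$ to be optimal. However, the method needs a family of curves with a fixed singular point worse than a cusp, and a surface in $\P^4$ has too few sections for this.
\end{remark}

\para{Corollary: vanishing cycles} Call a simple closed curve {\em admissible} if it is nonseparating and has $\phi$-winding number zero.

\begin{corollary}
In Theorem \ref{thm:A}, and in case (3) of Theorem \ref{thm:B}, a simple closed curve on $C$ is the vanishing cycle of a nodal degeneration if and only if it is admissible.
\end{corollary}
\begin{proof}
The vanishing cycles form one $\Gamma$-orbit of admissible curves (Section \ref{SS:known}), and $\Mod(C)[\phi]$ is transitive on admissible curves \cite{CS21}.
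\end{proof}

\para{Corollary: twists of globally generated bundles} For powers of a very ample line bundle, \cite{BS25} requires the exponent $7$.

\begin{corollary}
Let $A$ be a very ample line bundle on $X$ and let $\mathcal F$ be globally generated of rank $n-1$. Then $\Gamma_\cE=\Mod(C)[\phi]$ for $\cE=\mathcal F\otimes A^{3}$, leaving aside plane cubics and quartics. If $n\ge4$, the same holds for $\mathcal F\otimes A^2$.
\end{corollary}
\begin{proof}
The bundle $\mathcal F\otimes A^k$ is $k$-jet ample. On a surface other than $\P^2$, a general projection to $\P^3$ shows that $h^0(A^3)\ge16$. Also every curve has $\cE$-degree at least $3$.
\end{proof}

\para{Previous work} The homological version of the problem goes back to Janssen \cite{Jan}. In the mapping class group, toric surfaces were treated in \cite{CL1,CL2,Sal19,CS21}, and complete intersection curves in projective space in \cite{BS24}. The closest earlier result is that of \cite{BS25}. See \cite{Ban24,Ban26} for surfaces that are not simply connected, and \cite{CL2,Sal26} for hyperelliptic systems. The proofs in \cite{BS24,BS25} smooth a union of two divisors, a construction with no evident analogue for an indecomposable bundle. We use instead the push subgroup attached to a curve of winding number $\pm1$, which was introduced by Salter \cite{Sal19}. We also rely on the generating sets of Calderon--Salter \cite{CS21,CS23} and on a theorem of Portilla Cuadrado--Salter \cite{PS}. The word ``tether'' is borrowed from \cite{BS25}.

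\para{Overview of the argument} Let $C$ be close to a curve with a suitable singular point $p$, and let $b$ be a boundary component of the Milnor fiber. Cutting along $b$ produces a hole, which can be pushed along loops. It is enough to show that all of these pushes lie in $\Gamma$. Those that do form a subgroup of a fundamental group, and so define a covering space of the universal singular curve. We must find a section of this covering.

Since $\pi_1(X)=1$, the fundamental group of the universal curve is carried by one pencil together with one of its base points $q$. We take $q$ very close to $p$. Along the whole pencil, $q$ is then joined to $b$ inside some Milnor fiber, and the section comes from a local computation.

\para{Organization of the paper} Sections \ref{S:push}--\ref{S:tethers} contain the group theory, the local computations and the covering space. Theorem \ref{thm:A} is proved in Section \ref{S:A}. Sections \ref{S:pencil} and \ref{S:general} treat two complementary classes of surfaces, and Section \ref{S:B} deduces Theorem \ref{thm:B}.

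\section{$r$-spin mapping class groups and push subgroups}\label{S:push}

\subsection{Known results}\label{SS:known}
We describe $r$-spin structures by their winding number functions, as in \cite[Section 2]{BS25}.

\begin{theorem}[Calderon--Salter]\label{thm:CS}
Let $C$ be a closed surface of genus $g\ge5$.
\begin{enumerate}
\item Suppose that $2g$ simple closed curves meet pairwise at most once, that their intersection graph is a tree containing $E_6$, and that their complement is a disk. Then their twists generate $\Mod(C)[\psi]$, where $\psi$ is the $(2g-2)$-spin structure for which they are admissible.
\item Let $\psi$ be a $(2g-2)$-spin structure, let $a_i$ be nonseparating curves, and let $r'$ be the greatest common divisor of $2g-2$ and the $\psi(a_i)$. Then $\Mod(C)[\psi]$ and the $T_{a_i}$ generate $\Mod(C)[\psi\bmod r']$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem B]{CS23} followed by capping the boundary \cite[Lemma 3.21]{BS24}. Part (2) is \cite[Theorem C(3)]{CS21}.

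From now on $\cE$ is at least $1$-jet ample. The discriminant in $\P V$ is the dual variety of $\P(\cE)$, so it is irreducible. Suppose that $\Gamma\ne1$. Then the discriminant is a hypersurface, and the vanishing cycles form a single $\Gamma$-orbit. By Zariski's theorem, $\Gamma$ is generated by the twists about the vanishing cycles $a_i$ of a Lefschetz pencil.

The total space $Y\subset X\times\P^1$ of this pencil is the zero set of a section of the ample bundle $\cE\boxtimes\cO(1)$. By Sommese's Lefschetz theorem \cite[Section 7.1]{Laz}, $H_1(Y;\Z)=0$ and
\begin{equation}\label{eq:lef}
H_2(Y;\Z)\to H_2(X\times\P^1;\Z)\quad\text{is onto.}
\end{equation}
In particular some class meets the fiber once, so the $a_i$ span $H_1(C;\Z)$. They are therefore nonseparating, and admissible because their twists preserve $\phi$.

\subsection{Pushable loops}
Let $b$ be a simple closed curve with a preferred side on a surface $S$. Cut along $b$, collapse the boundary circle on the preferred side to a point $*$, and let $S_b$ be the component containing $*$.

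\begin{definition}[Pushable loop]
Let $b\subset C$ be nonseparating, and let $\Gamma_b\le\Gamma$ be the stabilizer of $b$ and its sides. A loop in $C_b$ based at $*$ is {\em pushable} if its point-push map is induced by an element of $\Gamma_b$. Here the boundary of $C_b$ is regarded as a puncture.
\end{definition}

The pushable loops form a $\Gamma_b$-invariant subgroup $P(b)\le\pi_1(C_b,*)$. We call a connected subset of $C_b$ containing $*$ pushable if all of its loops are. These notions are preserved by parallel transport.

\begin{lemma}\label{lem:handle}
Let $K\subset C_b$ be a pushable subcomplex. Let $c$ be a simple closed curve disjoint from $b$, with $T_c\in\Gamma$, that meets $K$ in a point or an arc. If some loop $\gamma$ in $K$ crosses $c$ exactly once, then $K\cup c$ is pushable.
\end{lemma}
\begin{proof}
The pushable loop $T_c(\gamma)$ runs once through $c\setminus K$. So it generates $\pi_1(K\cup c)$ together with $\pi_1(K)$.
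\end{proof}

\begin{proposition}\label{prop:criterion}
Suppose that $g\ge5$, that $C_b$ is pushable, and that $T_d\in\Gamma$ for some curve $d$ crossing $b$ once. Then $\Gamma=\Mod(C)[\phi]$.
\end{proposition}
\begin{proof}
{\em Step 1: many twists.} Let $S$ be $C$ cut along $b$, with preferred boundary component $b^+$ and other component $b^-$. Let $S'$ be $S$ with a disk glued to $b^+$. The kernel of $\Mod(S)\to\Mod(S')$ is the disk-pushing group $\pi_1(UTS')$ \cite[Section 4.2.5]{FM}. By hypothesis, its elements that map into $\Gamma$ surject onto the free group $\pi_1(S')$. Choose a splitting. It corresponds to a framing $\xi$ of $S'$ such that every push keeping the disk parallel to $\xi$ maps into $\Gamma$. These parallel pushes preserve $\xi$ relative to $\partial S$.

Any two arcs from $b^+$ to $b^-$ with the same endpoints differ by a disk push. Such a push is a parallel push times a power of $T_{b^+}$, and $T_{b^+}$ changes the winding number of the arc by $\pm1$. Call an arc {\em good} if it has the same endpoints and winding number as $d$. Then every good arc closes up to a curve whose twist lies in $\Gamma$.

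Let $c\subset S$ be nonseparating with $\xi$-winding number zero. Choose an arc $d'$ crossing $c$ once, and make it good by twisting about $b^+$. Then $T_c(d')$ is good as well. Since $T_{d'}T_c(d')=c$, we get $T_c\in\Gamma$.

{\em Step 2: a generating tree.} Take a chain $v_1,\dots,v_{2g-4}$ and attach a path $u,u'$ at $v_2$ or at $v_4$, with $u'$ a leaf. Either tree is realized by curves whose neighborhood is homeomorphic to $S'$. Consider the mod $2$ quadratic form equal to $1$ on the vertices. Splitting off $\langle u,u'\rangle$ shows that the two Arf invariants differ by the sum of its values on $v_1$ and $v_1+v_3$, which is $1$. Framings of $S'$ are classified by the Arf invariant \cite{Kaw}. Hence one of the two trees is realized by curves of $\xi$-winding number zero.

Isotope these curves so that the disk lies next to $u'$, and let $u''$ be a copy of $u'$ on the other side of the disk. Choose a good arc that crosses $u''$ once and misses the other curves. We obtain $2g$ curves in $C$ as in Theorem \ref{thm:CS}(1), with an $E_6$ centered at $u$. By Step 1, $\Mod(C)[\psi]\le\Gamma$ for a $(2g-2)$-spin structure $\psi$.

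{\em Step 3: the order of the root.} Apply Theorem \ref{thm:CS}(2) to the vanishing cycles $a_i$. It gives $\Mod(C)[\psi\bmod r']\le\Gamma$.

The complement of a smooth fiber in $Y$ retracts onto the union of $C$ and the thimbles. A framing of $C$ minus a point that induces $\psi$ trivializes $\omega_Y$ on the $1$-skeleton. The obstruction cocycle takes the value $2g-2$ on the top cell of $C$, and a value congruent to $\pm\psi(a_i)$ on the $i$th thimble. So modulo $r'$, the class $c_1(\omega_Y)$ is a multiple of the fiber class. But $\omega_Y$ is the restriction of $(\omega_X\otimes\det\cE)\boxtimes\cO(n-3)$. By \eqref{eq:lef}, $r'$ divides $c_1(\omega_X\otimes\det\cE)$, and so $r'\mid r$ by the Lefschetz $(1,1)$ theorem.

Finally, $\phi$ and $\psi$ agree modulo $r'$ on the $a_i$, which span homology. So they agree modulo $r'$ on all curves, and $\Mod(C)[\phi]\le\Mod(C)[\psi\bmod r']\le\Gamma$.
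\end{proof}

\section{Milnor fibers}\label{S:local}

\subsection{Space curves}
We use two simple singularities from Giusti's list \cite{Giu}:
\[
S_5=(x^2-y^2+z^2,\ yz),\qquad S_6=(x^2-y^2+z^3,\ yz).
\]
The first is the union of four general lines through the origin, and the second arises when two of the lines collide. Terms of degree at most $2$ give versal deformations of both. So if a section of a $2$-jet ample bundle has such a point, its local monodromy group lies in $\Gamma$.

\begin{lemma}\label{lem:S6}
Let $M\subset N$ be the Milnor fibers of an $S_5$ and of an $S_6$ to which it degenerates, and suppose that their monodromy groups lie in $\Gamma$.
\begin{enumerate}
\item Some vanishing cycle $d\subset N$ meets $M$ in one arc, joining the boundary components of the two colliding branches.
\item Let $b$ be a component of $\partial M$ that is nonseparating in $C$, with the side of $M$ preferred. Then $M_b$ is pushable. If the branch of $b$ does not collide, then $N_b$ is pushable.
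\end{enumerate}
\end{lemma}
\begin{proof}
Consider the deformations $x^2-y^2+ay+P(z)=0$, $yz=\epsilon$, with $P$ a monic cubic. They can be written as
\[
(xz)^2=\epsilon^2-a\epsilon z-z^2P(z),\qquad z\ne0.
\]
So $N$ is a double cover of a punctured disk, branched at five points that move freely. Near the $S_5$, four of them are close to the puncture, and $M$ lies over a smaller disk containing these. For (1), take the preimage of an arc from one of the four to the fifth.

The surface $M$ is a four-holed torus. Any smooth or irreducible nodal curve of genus one, with four marked smooth points, embeds in $\P^3$ as an intersection of two quadrics with the marked points at infinity. After a change of coordinates and a rescaling, its affine part is a small deformation of $S_5$, and this can be done along any path of such curves. Hence every nonseparating curve in $M$ is a vanishing cycle. The push along a nonseparating simple loop of $M_b$ is a difference of two such twists, and these loops generate $\pi_1(M_b)$. The last claim follows from Lemma \ref{lem:handle} applied to $d$.
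\end{proof}

\subsection{Plane curves}\label{SS:plane}
Now let $n=2$ and $\cE=L$. If a member of $|L|$ has an isolated singularity at $p$, then a general nearby pencil Morsifies it, because $L$ is very ample. So $\Gamma$ contains its geometric monodromy group \cite[Chapter 3]{AGV}.

In local coordinates at $p$, put $I=(y^2,x^2y,x^4)$. This ideal has colength $6$ and depends only on the direction of the $x$-axis. Write $f\in I$ as
\[
f=\alpha y^2+\beta x^2y+\gamma x^4+\cdots .
\]
Each simple root $c\in\C$ of $\alpha c^2+\beta c+\gamma$ gives a smooth branch $y=cx^2+\cdots$, along which $f_y$ vanishes to order $2$. Let $\cB(f)$ be the set of the corresponding boundary components of the Milnor fiber $M$ of $f$, with the side of $M$ preferred. If $\alpha\ne0$ and $\beta^2\ne4\alpha\gamma$, then $f$ has type $A_3$ and $\cB(f)$ consists of both components of $\partial M$.

\begin{definition}[Controlled subsurface]
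A subsurface $N\supset M$ is {\em controlled} if $N\setminus M$ is connected and $N_b$ is pushable for every $b\in\cB(f)$.
\end{definition}

\begin{lemma}\label{lem:controlled}
Let $N$ be the Milnor fiber of an isolated singularity $f_1$ whose monodromy group lies in $\Gamma$. Let $f\in I$ be a small deformation of $f_1$ whose zero set in the Milnor ball is singular only at $p$. Suppose that either
\begin{enumerate}
\item $f_1$ has type $E_7$ or $E_8$, and $f$ has type $A_3$; or
\item $f_1$ has multiplicity at least $5$, and $f$ has type $A_3$, $D_4$ or $D_6$.
\end{enumerate}
Then $N$ is controlled, and each $b\in\cB(f)$ is crossed once by a curve $d$ with $T_d\in\Gamma$.
\end{lemma}
\begin{proof}
(1) Label the standard vanishing cycles as follows. The central curve $c_0$ meets $c_1,c_2,c_3$. The curve $d$ is attached to $c_2$, and the chain $e_1,e_2,\dots$ is attached to $c_1$. The Weyl group has one conjugacy class of parabolic subgroups of type $A_3$, so the $A_3$ stratum of the versal base is connected. We may therefore take $M$ to be a neighborhood of $c_2\cup c_0\cup c_3$. The curve $d$ crosses each component of $\partial M$ once, so $N\setminus M$ is connected. The element $(T_dT_{c_2}T_{c_0}T_{c_3})^5$ exchanges these components, so it is enough to treat one of them.

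A neighborhood of $c_0\cup\dots\cup c_3$ has boundary $b_1\cup b_2\cup b_3$, where $b_i$ bounds a pair of pants with the two curves among $c_1,c_2,c_3$ other than $c_i$. Take $b=b_1$. Then $T_{c_2}T_{c_3}^{-1}$ is the push along a loop $\gamma_0$ parallel to $c_2$. By repeated use of Lemma \ref{lem:handle}, the chain $K=\gamma_0\cup c_0\cup c_1\cup e_1\cup e_2\cup\cdots$ is pushable.

A neighborhood of the $D_5$ configuration $c_0,\dots,c_3,d$ has boundary $b_2\cup z$, and $N_b$ retracts onto $K\cup z$. The $D_5$ relation \cite{Mat} expresses $T_zT_{b_2}^3$ in the twists of this configuration, so this element lies in $\Gamma_b$. The curve $e_1$ crosses $z$ once, and $b_2$ is carried by $K$. So $T_zT_{b_2}^3$ takes a loop around $e_1$ to a loop that runs once around $z$. Hence $N_b$ is pushable.

(2) Suppose that $Z(f)$ were a union of two curves in the ball, meeting only at $p$. Their intersection number would be at most $3$, by the type of $f$. It is also the linking number of two complementary sublinks of the link of $f_1$, which is at least $4$. So $N\setminus M$ is connected.

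The genus of $N$ is at least $6$. By \cite[Theorem A]{PS}, in genus at least $5$ and outside types $A$ and $D$, the geometric monodromy group is the full stabilizer of the Hamiltonian framing relative to $\partial N$. Along the branch of $b$, the Hamiltonian field is a unit times $x^2\partial_x$. It therefore extends without zeros over the disk capping $b$ in $N_b$. Parallel pushes of this disk preserve the framing, so $N_b$ is pushable. Finally, $b$ has winding number $\pm1$. So any curve in $N$ crossing $b$ once acquires winding number zero after twisting about $b$.
\end{proof}

\section{Tethers}\label{S:tethers}

Let $\Lambda\subset V$ be a linear subspace whose general member $s$ has an isolated singularity at $p$, with at least two branches. Suppose in this section that $Z(s)\setminus p$ is smooth and connected. Let $\Lambda^\circ\subset\P\Lambda$ be the locus of members that are transverse to zero away from $p$ and have the general singularity type at $p$. Suppose given a nonempty set $\cB(s)$ of boundary components of the Milnor fiber $M$, varying continuously with $s\in\Lambda^\circ$. We regard a point $x\in Z(s)\setminus p$ as a point of $C\setminus M$, for a nearby smooth curve $C$.

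\begin{definition}[Tether]
A {\em tether} at $x$ is a choice, for each $b\in\cB(s)$, of a homotopy class of paths from $*$ to $x$ in $C_b$ modulo $P(b)$. We require each class to be fixed by the local monodromy group of $M$.
\end{definition}

The last condition makes the set of tethers independent of the smoothing $C$. Since parallel transport preserves pushability, tethers form a covering space
\[
\Omega\to\cC=\{(s,x): s\in\Lambda^\circ,\ x\in Z(s)\setminus p\}.
\]
Suppose that $N\supset M$ is a subsurface such that each $N_b$ is pushable and contains $x$. Then the paths inside the $N_b$ define a single tether at $x$, the {\em preferred tether} of $N$. Nested subsurfaces of this kind have the same preferred tether.

\begin{lemma}\label{lem:vk}
Suppose that $M_b$ is pushable, and that $\Omega$ has a section over $C\setminus M$ which is given by paths in $M_b$ at each component of $\partial M$ other than $b$. Then $C_b$ is pushable. In particular, this holds if a section over $C\setminus M$ contains a preferred tether of a controlled subsurface.
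\end{lemma}
\begin{proof}
The connected covering of $C_b$ defined by $P(b)$ has sections over $M_b$ and over $C\setminus M$, and they agree on the overlap.
\end{proof}

The next statement is where $\pi_1(X)=1$ does its work. Write $\Lambda(-q)$ for the members vanishing at $q$.

\begin{proposition}\label{prop:descent}
Let $X^\circ\subset X\setminus p$ be a dense Zariski open set on which $\Lambda$ generates $\cE$, and which is covered by members of $\Lambda^\circ$. Suppose that the general member meets each divisorial component of $X\setminus X^\circ$ transversely, at some smooth point of $X\setminus X^\circ$ other than $p$. Let $q$ be a general point and let $\ell\subset\P\Lambda(-q)$ be a general line. Then every section of $\Omega$ over $(\ell\cap\Lambda^\circ)\times\{q\}$ extends over $\cC$.
\end{proposition}
\begin{proof}
The preimage $\cC^\circ\subset\cC$ of $X^\circ$ is Zariski open in a projective bundle over $X^\circ$, and it meets every fiber. So the sequence
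\[
\pi_1(\cC_q)\to\pi_1(\cC^\circ)\to\pi_1(X^\circ)\to1
\]
is exact for a general fiber $\cC_q$ \cite[Lemma 1.5]{Nor}. Also $\pi_1(\cC^\circ)\to\pi_1(\cC)$ is onto. Hence $\pi_1(\cC_q)$ has normal image in $\pi_1(\cC)$, and the cokernel is a quotient of $\pi_1(X^\circ)$. The latter group is normally generated by meridians of divisors. Each meridian bounds a disk in some $Z(s)\setminus p$, so the cokernel is trivial. Finally, $\ell\cap\Lambda^\circ$ carries $\pi_1(\cC_q)$ by Zariski's theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{S:A}

Let $k=2$ if $n\ge4$ and $k=3$ if $n=3$, so that $\cE$ is $k$-jet ample and $k^{n-1}\ge8$. A section whose leading term at a point is general of degree $k$ has as Milnor fiber an affine complete intersection of type $(k,\dots,k)$. Hence $g\ge5$.

Fix a point $p$, local coordinates, and a general local splitting $\cE\cong\cO^2\oplus\cO^{n-3}$. Write $s=(s',s'')$, and use subscripts for homogeneous parts. Consider the sections with $s(p)=0$ and $s'_1=0$. A {\em root} of such a section is a direction $w\in\P^{n-1}$ with $s_2'(w)=0$ and $s''_1(w)=0$. It is simple if the square matrix
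\[
A_w(s)=\bigl(2s'_2(w,\cdot),\,s''_1\bigr):T_pX/w\to\cE_p
\]
is invertible. In general the roots are the four common zeros of two conics in the plane $s_1''=0$, and $s$ has an $S_5$ at $p$.

Fix a general direction $w_0$, and let $\Lambda$ consist of the sections as above that have $w_0$ as a root. Let $\cB(s)=\{b\}$, where $b$ belongs to the branch tangent to $w_0$.

\para{Step 1: Collisions} For $w_1\ne w_0$, the subspace $\Lambda(w_1)\subset\Lambda$ of sections having $w_1$ as a root has codimension $n-1$. So the pairs $(s,w_1)$ form an irreducible variety. Thus each of the three other roots of a general $s\in\Lambda$ is a general direction, and monodromy permutes them transitively.

On $\Lambda(w_1)$ the entries of $A_{w_1}$ are independent, apart from $n-3$ zeros in one column. So $\det A_{w_1}=0$ is an irreducible hypersurface. We claim that its general member has an $S_6$, with $w_1$ double and $w_0$ simple. One example suffices. Take coordinates $x,y,z,u_1,\dots,u_{n-3}$ with $w_1=\partial_z$ and $w_0=\partial_x+\partial_y$. If $n=3$, prescribe the normal form of $S_6$ as a $3$-jet. If $n\ge4$, prescribe the $2$-jet
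\[
s'=(x^2-y^2+\kappa u_1z,\ yz),\qquad s''=(u_1-\kappa'z^2,\ u_2,\dots,u_{n-3}),
\]
lifting jets to sections linearly. After we eliminate the $u_i$, the coefficient of $z^3$ in the first equation is $\kappa\kappa'$ plus an affine function of $(\kappa,\kappa')$. It is nonzero in general, which proves the claim.

Exchanging $w_0$ and $w_1$, we also find an $S_6$ in $\Lambda$ with $w_0$ double. So in the general member, the branch $w_0$ is joined outside $M$ to one of the other branches, and by transitivity to all three. Hence $C\setminus M$ is connected. Lemma \ref{lem:S6}(1) also gives a vanishing cycle $d$ crossing $b$ once.

\para{Step 2: The base locus} Let $T\subset X\setminus p$ be the set where $\Lambda$ does not generate $\cE$. We claim that $\dim T\le1$ and that the general $Z(s)$ misses $T$. By Bertini's theorem, $Z(s)\setminus p$ is then smooth. If $n=3$, then $T$ is empty by $3$-jet ampleness. So let $n\ge4$.

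The sheaf $\fm_p^2\cE$ is globally generated. Its sections define a morphism $\Phi$ on the pullback of $\P(\cE)$ to the blowup of $X$ at $p$. This morphism embeds the exceptional divisor $\Delta=\P^{n-1}\times\P^{n-2}$. By ampleness it contracts no curve disjoint from $\Delta$. Hence its fibers have dimension at most $1$.

If a covector $\eta\in\cE_q^*$ annihilates $\Lambda$, then $\Phi(q,\eta)$ lies on the line $\Phi(w_0\times\P^1)$, where $\P^1$ parametrizes the combinations of the two components of $s'$. Suppose first that the fiber of $\Phi$ over a general point of $\Phi(\Delta)$ is finite. Then the pairs $(q,[\eta])$ form a set of dimension at most $1$. So the locus where $\Lambda\to\cE_q$ has corank $j\ge1$ has dimension at most $2-j$. Vanishing at one of its points imposes $n-1-j>2-j$ conditions, and the claim follows.

Otherwise $\Phi(\Delta)$ is the whole image of $\Phi$. Then no nonzero section vanishes to order $3$ at $p$, and the jet bundle $J^2\cE$ is trivial. So $\Sym^2T_X\otimes\cE^*$ is globally generated, $T_X$ is ample, and $X=\P^n$ by Mori's theorem \cite{Mor}. The triviality of $\det J^2\cE$ gives $\det\cE=\cO(2n-2)$. On a line every summand of $\cE$ has degree at least $2$, so $\cE(-2)$ is trivial on lines and hence trivial. In this case $T$ is the line through $p$ in the direction $w_0$, with $p$ removed. A general $s''$ has no zero on $T$.

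\para{Step 3: Divisors} We claim that for each prime divisor $D$, the general $Z(s)$ meets $D$ away from $p$. Let $m$ be the multiplicity of $D$ at $p$. A general section of $\fm_p^k\cE$ shows that
\[
D\cdot Z(s)\ge k^{n-1}m\ge8m.
\]
The same argument at a point of $D$ shows that $D\cdot Z(s)>0$. So it is enough to bound the local intersection number at $p$ by $5m$.

Each of the three moving branches contributes $m$. The remaining branch is $tw_0+t^2a+\cdots$, where $a=-A_{w_0}(s)^{-1}v(s)$ and $v(s)=(s_3'(w_0),s_2''(w_0))$. By jet ampleness, some $s^0\in\Lambda$ has $A_{w_0}(s^0)=0$ and $v(s^0)\ne0$. For the section $s^0+\epsilon s$, the vector $\epsilon a$ tends to $-A_{w_0}(s)^{-1}v(s^0)$, and the matrix $A_{w_0}(s)$ is arbitrary. So $s\mapsto a$ is dominant. The strict transform of the branch therefore has a general tangent direction, and the branch contributes at most $2m$. This proves the claim.

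Let $X^\circ$ be the set of points outside $T\cup p$ that lie on members of $\Lambda^\circ$. It is open, and by Steps 2 and 3 its complement contains no divisor. So Proposition \ref{prop:descent} applies.

\para{Step 4: A section over a pencil} As $q$ tends to $p$ in a direction $w_1$, the subspace $\Lambda(-q)$ tends to $\Lambda(w_1)$. Let $\ell_0\subset\P\Lambda(w_1)$ be a general line. Take a general such $q$ very close to $p$, and a general line $\ell\subset\P\Lambda(-q)$ very close to $\ell_0$.

The root $w_1$ is simple except at finitely many members of $\ell_0$. Away from small disks around these members, the implicit function theorem on the blowup puts $q$ on a branch at $p$ with direction close to $w_1$. Attach to $M$ a collar along this branch that contains $q$, and take its preferred tether. At each exceptional member we have an $S_6$ in which $b$ does not collide, by Step 1. Over the disk around it, take the preferred tether of its Milnor fiber. Lemma \ref{lem:S6} justifies both choices. The subsurfaces are nested on the overlaps, so we obtain a section of $\Omega$ over $(\ell\cap\Lambda^\circ)\times\{q\}$.

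By Proposition \ref{prop:descent}, the section extends over $\cC$. It is given by paths in $M_b$ at one moving branch, and hence at all three by transitivity. So $C_b$ is pushable by Lemma \ref{lem:vk}, and Proposition \ref{prop:criterion} completes the proof. \qed

\section{Linear systems containing five fibers of a pencil}\label{S:pencil}

For the rest of the paper, $X$ is a surface and $L$ is very ample. We write line bundles additively.

\begin{proposition}\label{prop:pencil}
Suppose that $L-5F$ is effective for an irreducible curve $F$ with $h^0(F)\ge2$ and $e=L\cdot F\ge3$. Then there is a curve $b$ such that $C_b$ is pushable and some vanishing cycle crosses $b$ once.
\end{proposition}
\begin{proof}
{\em Step 1: a net.} Choose a pencil $\langle a_0,a_1\rangle\subset H^0(F)$ containing $F$, and $0\ne w\in H^0(L-5F)$. Put $t=a_1/a_0$ and $\sigma=wa_0^5$. We write sections of $L$ as functions by dividing by $\sigma$. Thus $V$ contains the polynomials in $t$ of degree at most $5$.

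Choose a general $u\in V$, and then translate $t$ so that $F_0=\{t=0\}$ is a general fiber. On the smooth connected curve $F_0\setminus Z(\sigma)$, the function $u$ is a proper map $u_0$ to $\C$ of degree $e$. By biduality, its critical points $p_1,\dots,p_m$ are nondegenerate and have distinct values.

Near $p=p_1$ we can write $u=y^2+\kappa(t)$. After subtracting a polynomial from $u$, we have $\kappa=O(t^6)$. Put
\[
\Lambda=\langle u,t^4,t^5\rangle .
\]
Its general member has an $A_3$ at $p$. The other base points are the intersections of $Z(u\sigma)$ with the reduced curve $Z(w)$, and $e-2\ge1$ points of $F_0$. At each of these the general member is smooth and transverse to $Z(w)\cup F_0$.

Off this curve, $\Lambda$ defines the map $\varphi=(u/t^5,1/t)$ to $\C^2$. It has finite fibers. Indeed, being constant on a component of a fiber of $t$ imposes at least two conditions on $u$ for a general fiber, and at least one for each of the finitely many other components. So all but finitely many points off $Z(w)\cup F_0$ lie on members of $\Lambda^\circ$, and the general member is irreducible. Hence Proposition \ref{prop:descent} applies. By Lemma \ref{lem:vk}, it remains to find a preferred tether of a controlled subsurface that is fixed by the monodromy of $\ell=\P\Lambda(-q)$.

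{\em Step 2: paths.} Rescale $u$ so that the critical values $c_j=u_0(p_j)$ satisfy $|c_j|>3$ for $j\ge2$. Join the disk $\{|c|\le2\}$ to these values by disjoint paths. Let $\pi_1,\dots,\pi_m$ be the resulting transpositions in the monodromy of $u_0$. They generate a transitive group and $e\ge3$, so some $\pi_j$ does not commute with $\pi_1$. If $\pi_i=\pi_1$ with $i\ge2$, slide the $i$th path past the nearest such $\pi_j$. This changes $\pi_i$ and none of the others. So we may assume that $\pi_j\ne\pi_1$ for all $j\ge2$, and after renumbering that $\pi_2$ does not commute with $\pi_1$.

For $j\ge2$, let $\Delta_j$ be a thin neighborhood of the disk and the $j$th path. The component $\tilde\Delta_j$ of $u_0^{-1}(\Delta_j)$ through $p$ is a disk of degree $2$ or $3$ over $\Delta_j$, and $\tilde\Delta_2$ has degree $3$.

{\em Step 3: the pencil.} Take a general $q$ close to a point of $F_0$ at which $u_0=1$, on one of the two sheets through $p$. Put $\theta=t(q)$ and $\tau=t/\theta$. The members of $\ell$ are
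\[
\Psi_\nu(\tau)=u/u(q),\qquad \Psi_\nu(\tau)=\tau^4(1-\nu+\nu\tau),\qquad\nu\in\P^1.
\]
As $q$ approaches $F_0$, they converge on compact sets to the curves $\Psi_\nu(\tau)=u_0$. The polynomial $\Psi_\nu$ has the critical values $0$ and
\[
c(\nu)=4^4(1-\nu)^5/(5^5\nu^4).
\]
The function $c$ is branched only over $0,1,\infty$. So $\{|c(\nu)|\ge2\}$ consists of two disks $A_0\ni0$ and $A_\infty\ni\infty$, and $c$ is injective on $A_\infty$.

We claim that every singular member in $A_\infty\setminus\infty$, meaning a member outside $\Lambda^\circ$, has $c(\nu)$ close to one of $c_2,\dots,c_m$. The members in $A_\infty$ converge uniformly to $t^5$, which is the line at infinity of $\C^2$. So a limit of their singular points is a place of the critical curve of $\varphi$ whose image is tangent to that line. At such a place $1/t$ is unbounded. Since $F_0$ is general, the place is one of the $p_j$.

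Near $p_j$, write $u=y^2+\kappa_j(t)$. The member is singular there when $\Psi_\nu(\tau)-\kappa_j(\theta\tau)/u(q)$ has a multiple root. For $j=1$ this happens only at $p$. For $j\ge2$ and large $\nu$ there is one simple root near $1$, and there are four simple roots with $\tau^4\approx-c_j/\nu$. For bounded $\nu$, a multiple root forces $c(\nu)\to c_j$. This proves the claim.

{\em Step 4: the tether.} Let $O_j=\{\nu: c(\nu)\in\Delta_j\}$. For $\nu\in O_j$, consider the part of $\{\Psi_\nu=u_0\}$ over $\tilde\Delta_j$. After shrinking $O_j$ slightly and smoothing at $p$, it gives a locally trivial family of subsurfaces $N_j$ containing $M$ and $q$.

Suppose that $\tilde\Delta_j$ has degree $3$. A homeomorphism $\Delta_j\cong\C$ identifies this part with a curve $P_5(\tau)=P_3(y)$ in the versal deformation of $E_8$. By Riemann's existence theorem, every motion of the critical values of $P_5$ is matched by a motion of a quintic with critical values in $\Delta_j$. This takes place in $|L|$. So $\Gamma$ contains the $E_8$ monodromy group of $N_j$. By Lemma \ref{lem:controlled}(1), $N_j$ is controlled and a vanishing cycle crosses $b$ once. If $\tilde\Delta_j$ has degree $2$, then $N_j$ is a Milnor fiber of type $A_4$. It is isotopic into $N_2$ when $|c(\nu)|<2$, so it too is controlled.

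At a base point with $|c(\nu)|<2$, all the $N_j$ contain the $A_4$ piece over $\{|c|\le2\}$. They therefore have the same preferred tether at $q$, and it is fixed by the loops in every $O_j$.

Let $\Delta_2'$ be a slightly thinner version of $\Delta_2$, and put $O_0=\{\nu\in A_0: c(\nu)\notin\overline{\Delta'_2}\}$. For $\nu\in O_0$, the component over $\Delta_2'$ that contains $M$ is a Milnor fiber of type $E_6$. It contains $q$, by continuity from $\nu=0$. It lies in $N_2$ over $O_0\cap O_2$, so it is controlled. Hence the tether is fixed by the loops in $O_0\cup O_2$, a set which contains $\P^1\setminus A_\infty$. By Step 3, these loops and the loops in the $O_j$ generate $\pi_1(\ell\cap\Lambda^\circ)$.
\end{proof}

\section{The remaining linear systems}\label{S:general}

In this section we assume:
\begin{equation}\label{eq:hyp}
h^0(L)\ge16,\quad\text{and}\quad h^0(L-5D)=0\ \text{ for all irreducible $D$ with }h^0(D)\ge2.
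\end{equation}
Choose a very general point $p$ and tangent direction $v$. Since $\Pic(X)$ is countable, every irreducible curve through $p$ moves in its linear system, and $(p,v)$ is general for every complete linear system. Let $I$ be the ideal of Section \ref{SS:plane} with $v=\partial_x$. Put $\Lambda=V\cap I$ and $V_j=V\cap\fm_p^j$, and let $h_j=\dim V_j/V_{j+1}$.

\subsection{Sections at a general point}
Differentiating with respect to $p$ shows that the partial derivatives of a form in $V_{j+1}/V_{j+2}$ lie in $V_j/V_{j+1}$. A general partial derivative is injective on any proper subspace of the binary forms of a given degree. Hence $h_{j+1}\le h_j$ whenever $h_j\le j$.

\begin{lemma}\label{lem:jets}
We have $h_3,h_4\ge2$ and $h_5\ge1$. The general $f\in\Lambda$ has type $A_3$, $D_4$ or $D_6$ at $p$, and $\cB(f)\neq\emptyset$. If $h_3=4$, the type is $A_3$.
\end{lemma}
\begin{proof}
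Since $h_0+\dots+h_4\le15$, we have $h_5\ge1$. Suppose that $h_4\le1$. Then the last nonzero space $V_j$ has $j\ge5$ and $h_{j-1}=h_j=1$. Its generator $f_p$ has leading form $t^j$, for a linear form $t$. As $p$ moves in the direction $t=0$, the derivative of $f_p$ stays in $V_j$. So $[f_p]$ is constant along the integral curve of this direction, and vanishes there to order $j$. This contradicts \eqref{eq:hyp}. Thus $h_4\ge2$, and so $h_3\ge2$.

As $h_3\ge2$, some $f\in\Lambda$ has $\alpha=0$ and $\beta\ne0$. If $\alpha$ does not vanish identically on $\Lambda$, the general type is therefore $A_3$. This is the case if $h_2=3$, and in particular if $h_3=4$.

Otherwise $h_2=h_3=2$. In suitable coordinates the quadratic forms are $\langle s^2,t^2\rangle$ or $\langle st,t^2\rangle$, and the cubic forms are then $\langle s^3,t^3\rangle$ or $\langle st^2,t^3\rangle$. The first case gives $D_4$. In the second, trivialize $L$ by a section, and choose $\partial_s$ along the common root of the quadrics at every nearby point. Then all $f\in V$ satisfy one equation $f_{ss}=af_t+a'f_s$. If $a\equiv0$, then $X$ is covered by lines $D$ with $D^2=0$, and $h^0(L-5D)\ge h^0(L)-10>0$. So we may assume $a(p)=1$. For the weights $(1,2)$, the leading form of $f$ solves $f_{ss}=f_t$. For $f\in V_3$ containing the term $st^2$, it is a multiple of $s(s^4+20s^2t+60t^2)$. This has type $D_6$.
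\end{proof}

\begin{lemma}\label{lem:count}
\begin{enumerate}
\item For every irreducible curve $D$ through $p$, the restriction $\Lambda|_D$ has dimension at least $2$.
\item The sections that are nonreduced at $p$ have codimension at least $3$ in $\Lambda$.
\item If $h_3\le3$, they have codimension at least $2$ in $V_5$, and $\dim V_5\ge4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D\ni p$ be irreducible. In (2) and (3) it will be the multiple component. Put
\[
m=\dim|D|\ge1,\qquad \rho_j=h^0(L-jD)-h^0(L-(j+1)D).
\]
Then $\rho_0+\dots+\rho_4=h^0(L)\ge16$. Multiplication by $H^0(D)$, restricted to $D$, gives $\rho_j\ge\rho_{j+1}+m-1$ whenever $\rho_{j+1}>0$. In particular $\rho_0\ge4$ and $\rho_0+\rho_1\ge7$.

For an ideal $J$ at $p$, let $\rk_k(J)$ be the rank of $H^0(L-kD)\to\cO_p/J$. The codimension of $H^0(L-kD)\cap J$ in $V\cap J$ is
\begin{equation}\label{eq:codim}
\rho_0+\dots+\rho_{k-1}+\rk_k(J)-\rk_0(J).
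\end{equation}
Here $\rk_0(I)\le6$. In (3) we have $\rk_0(\fm_p^5)\le12$, so $\dim V_5\ge4$.

{\em The case $m=1$.} Now $p$ is a general point of a general member of a pencil. Take coordinates with $D=\{x=0\}$ and $v=\partial_x$. For each $i<\rho_j$ there is a section $x^j(y^i+O(y^{i+1}))+O(x^{j+1})$. So for a monomial ideal $J$, the rank $\rk_k(J)$ is at least the number of such monomials $x^jy^i\notin J$ with $j\ge k$.

(1) We need $\rho_0+\rk_1(I)\ge8$, so assume $\rho_0\le7$. Then $\rho_1\ge3$ and $\rho_2\ge1$. If $\rho_3\ge1$, then $\rk_1(I)\ge4$. If $\rho_3=0$, then $\rho_0\ge6$ and $\rk_1(I)\ge3$.

(2) We need $\rho_0+\rho_1+\rk_2(I)\ge9$. If $\rho_3\ge1$, then $\rk_2(I)\ge2$. If $\rho_3=0$, then $\rho_0+\rho_1\ge11$.

(3) It suffices that
\[
\rho_0+\rho_1+\min(\rho_2,3)+\min(\rho_3,2)+\min(\rho_4,1)\ge14.
\]
If $\rho_2\le2$, the sum is at least $h^0(L)-1$. If $\rho_2\ge3$, then $\rho_3=0$, since otherwise $h_3=4$. So $\rho_0+\rho_1\ge11$.

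{\em The case $m\ge2$.} Now $|D|$ defines a generically finite map, so it separates $1$-jets at $p$. Note also that in a linear system, multiplicity $j$ at a general point imposes at least $j$ conditions, if some member attains it.

(1) The nonzero $\rho_j$ decrease strictly, so $\rho_0\ge6$. Again assume $\rho_0\le7$. If $D$ is smooth at $p$, then $\rk_1(I)\ge2$, because $|L-D|$ separates the tangent vector $v$. If $D$ is singular at $p$, then $m\ge3$, which forces $m=3$ and $(\rho_j)=(7,5,3,1,0)$. So $D$ is the only member singular at $p$, and it has multiplicity $2$. Its equation is not in $I$, because $v$ is general. Thus $\rk_1(I)\ge1$.

(2) Consider the sections $\delta^2u\in\Lambda$, where $\delta\in H^0(D)$ vanishes at $p$ and $u\in H^0(L-2D)$. Either $\delta$ vanishes on $v$ or $u(p)=0$. So these sections form a cone of dimension at most $m-2+h^0(L-2D)$, and we need $\rho_0+\rho_1\ge m+7$. Since $\rho_2\ge1$, we have $\rho_0+\rho_1\ge3m-1$, which suffices for $m\ge4$. For $m\le3$, note that $\rho_0+\rho_1\le9$ would give $h^0(L)\le9+3+2+1$.

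(3) Here $\rho_3=0$, since otherwise products of three sections of $D$ would give $h_3=4$. Suppose that $\delta^2u\in V_5$. According as $\delta$ has multiplicity $1$, $2$ or more, the numbers of conditions on $(\delta,u)$ are at least $(1,3)$, $(3,1)$ or $(4,0)$. So these sections form a cone of dimension at most $m+\rho_2-4$, and we need $\rho_0+\rho_1\ge m+10$. We have $\rho_0+\rho_1\ge2\rho_2+3m-3$ and $\rho_0+\rho_1\ge16-\rho_2$. Together these give $3(\rho_0+\rho_1)\ge3m+29$, which suffices.
\end{proof}

\begin{lemma}\label{lem:pencil}
There is a general line $\ell\subset\P\Lambda$, with a simple base point $q\ne p$, that has the following property. It is covered by finitely many connected open sets $O_i$, and there are concentric balls $B_i\ni q$ about $p$, such that the members in $\overline{O_i}$ are transverse to $\partial B_i$ and the general ones cut out controlled subsurfaces of $B_i$. Moreover, each $b\in\cB$ is crossed once by a curve $d$ with $T_d\in\Gamma$.
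\end{lemma}
\begin{proof}
We first find a special line $\ell_0$. If $h_3\le3$, take a general line in $\P V_5$. By Lemma \ref{lem:count}(3), all of its members have isolated singularities at $p$. Use finitely many of their Milnor balls, and apply Lemma \ref{lem:controlled}(2).

If $h_3=4$, then by Lemma \ref{lem:jets} and the generality of $v$ we can prescribe the $3$-jet of a section, together with its coefficients of $x^4$, $x^3y$ and $x^5$. Let $\ell_0$ be spanned by sections $f_1,f_2$ for which these data are $y^3+x^3y$ and $y^2+x^5$. Then $f_1$ has type $E_7$, and every $f_2+\lambda f_1$ has type $A_4$. Near $f_1$, use its Milnor ball and Lemma \ref{lem:controlled}(1). Elsewhere use a smaller Milnor ball for the $A_4$. On the overlap its Milnor fiber lies in that of $f_1$, so it is controlled too.

In both cases the members of $\ell_0$ vanish to order at least $5$ on the $x$-axis, while some $f'\in\Lambda$ vanishes there to order exactly $4$. So as $q$ tends to $p$ along this axis, the lines
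\[
\{f-(f(q)/f'(q))f': f\in\ell_0\}\subset\P\Lambda(-q)
\]
tend to $\ell_0$. The pairs $(\ell,q)$ with $\ell\subset\P\Lambda(-q)$ and $q$ outside the base locus of $\Lambda$ form an irreducible variety. By Lemma \ref{lem:count}(1), the map $\varphi$ defined by $\Lambda$ is generically finite, so this variety dominates the Grassmannian. Take a general nearby pair.
\end{proof}

\subsection{Removing the base locus}
The general member of $\Lambda$ could have fixed components or singular points away from $p$, so Proposition \ref{prop:descent} does not apply directly. We remove them by a $C^\infty$ perturbation.

\begin{definition}[Quasi-pencil]
A {\em quasi-pencil} is a pair $(s_0,s_1)$ of smooth sections of $L$ such that the set $\Sigma$ of common zeros and of critical points of $s_1/s_0$ is finite, and the $s_i$ are holomorphic near $\Sigma$. In a family we require this to hold locally uniformly.
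\end{definition}

By adding small polynomials near $\Sigma$, cut off by bump functions, we can make a quasi-pencil {\em generic}. This means that the base points are simple and the critical points are nondegenerate with distinct values. Each failure has real codimension $2$, so the same can be done along a path. Hence a regular fiber carries a monodromy group that is constant along paths of quasi-pencils. The quasi-pencils below are joined to holomorphic Lefschetz pencils, so this group is $\Gamma$.

Our quasi-pencils will agree near $p$ with lines in $\P\Lambda$. A {\em jump value} is a member at which the singularity at $p$ is not the general one. We make these quasi-pencils generic only away from $p$, keeping the critical values distinct from the jump values. The covering $\Omega$ is then defined, as in Section \ref{S:tethers}, over the remaining fibers minus $p$. A tether at a base point $q\neq p$ is {\em fixed} if it extends to a section of $\Omega$ at $q$ over all these fibers.

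Consider a path along which the jump values stay distinct, no other point of $\Sigma$ tends to $p$, and $q$ remains simple. Once made generic away from $p$, it is an isotopy of fibrations. So it carries fixed tethers to fixed tethers.

\begin{proposition}\label{prop:general}
Under \eqref{eq:hyp}, $C_b$ is pushable for every $b\in\cB$.
\end{proposition}
\begin{proof}
{\em Step 1: a family of quasi-pencils.} Take $(\ell,q)$ from Lemma \ref{lem:pencil}, a general net in $\Lambda$ containing $\ell$, and a general $f_0\in\ell$. Let $\ell_\mu$, for $\mu\in\P^1$, be the lines of the net through $f_0$, with $\ell_{\mu_0}=\ell$. Let $B_0$ be a Milnor ball for $f_0$ containing no other base point of $\ell$.

By Lemma \ref{lem:count}(2), all members of the net are reduced at $p$. By Lemma \ref{lem:count}(1) and Bertini's theorem, the only component of $Z(f_0)$ through $p$ is its irreducible moving part. So no $\ell_\mu$ has a fixed or multiple component through $p$. Thus some spherical shell in $B_0$ contains no base point or critical point of $\ell_\mu$, and the same shell works for nearby $\mu$. A partition of unity in $\mu$ now gives functions $\chi_\mu$ that vanish near $p$, equal $1$ outside $B_0$, and are locally constant off such shells.

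Let $\sigma$ be a general linear map from the net to $V$, and let $\epsilon$ be small. The sections
\[
f+\epsilon\chi_\mu\sigma(f),\qquad f\in\ell_\mu,
\]
form a quasi-pencil $\mathcal P_\mu$. Indeed, $\Sigma$ misses the shells. Between the shells it is a compact analytic subset of a ball. Outside them we have a pencil in a general net of $|L|$, and such a net has no nonreduced members. Deforming $\chi_\mu$ to $1$ joins $\mathcal P_\mu$ to a holomorphic pencil.

The fibers over $f_0$ coincide outside $B_0$, and they are $C^1$-close to $Z(f_0)$ inside. So we may identify them with one curve, whose smoothing at $p$ we call $C$. The surface $C\setminus B_0$ is a deformation retract of $C\setminus M$. It is connected, because all branches at $p$ lie on the moving part of $Z(f_0)$.

{\em Step 2: fixed tethers.} The fibers of $\mathcal P_{\mu_0}$ over $O_i$ are still transverse to $\partial B_i$. Being controlled is invariant under parallel transport, so they still cut out controlled subsurfaces. These are nested, and so their preferred tethers at $q$ form a fixed tether. Let $W$ be its component in the restriction of $\Omega$ to $C\setminus M$.

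Every $x\in C\setminus B_0$ is a base point of $\mathcal P_{\mu(x)}$, for a nonconstant holomorphic function $\mu(x)$. Outside a finite set of $\mu$, which does not contain $\mu_0$, the jump values are distinct and no other point of $\Sigma$ tends to $p$. Also $x$ is a simple base point for all but finitely many $x$. We can therefore carry the fixed tether along a general path in $C\setminus B_0$. It follows that every point of $W$ over every base point of $\mathcal P_{\mu_0}$ other than $p$ is fixed.

{\em Step 3: components of fibers.} We claim that every irreducible component $Z$ of a fiber of $\mathcal P_{\mu_0}$ contains a base point other than $p$.

First let $D\ni p$ be a component of a member of $\ell$. The line $\ell$ corresponds to a general linear space $\Pi$ of codimension $2$ in the target of $\varphi$. By Lemma \ref{lem:count}(1), $\varphi(D)$ is a curve. It lies in a hyperplane containing $\Pi$, so it meets $\Pi$. But $\Pi$ misses the images of the exceptional curves in a resolution of $\varphi$. Hence $D$ contains a base point of $\ell$ other than $p$. So for any nonzero effective divisor $D$ supported on a member of $\ell$, and any other member $f'$,
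\[
D\cdot L>(D\cdot Z(f'))_p.
\]
Now $Z$ is a positive cycle in a small neighborhood of a member of $\ell$, and it is homologous there to such a divisor $D$. Its total intersection number with another fiber, and the contribution near $p$, are those of $D$. So $Z$ meets that fiber away from $p$, which proves the claim.

{\em Step 4: conclusion.} Blow up $X\setminus p$ at the base points, and remove the critical fibers and the jump fibers. By Step 2, $W$ extends to a connected covering of the result, and this covering is trivial along every exceptional sphere. By Step 3, every component of a removed fiber has a meridian on such a sphere. These meridians normally generate the fundamental group, because $X\setminus p$ is simply connected. So $W$ has degree one, and Lemma \ref{lem:vk} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{S:B}

Suppose first that $X$ is covered by curves of degree at most $2$. Since $L^2\ge14$, the Hodge index theorem shows that they are the fibers of a map to $\P^1$. Lines give case (1).

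For conics, $\Gamma$ commutes with the involution of the double cover $C\to\P^1$. Contract one line in each singular fiber. The image of $L$ is a very ample bundle $L'$ on a Hirzebruch surface. Its sections are $a_2(t)y^2+a_1(t)y+a_0(t)$, with $\deg a_1\le g+1$, and $16\le h^0(L')=3g+6$. A Lefschetz pencil in $|L|$ has irreducible members, so it maps to a Lefschetz pencil in $|L'|$. Hence $\Gamma_L=\Gamma_{L'}$. The curve $y^2+t^{g+1}y=0$ has an $A_{2g+1}$ point. So $\Gamma$ contains the twists about a chain of $2g+1$ curves, and these generate the centralizer of the involution by the Birman--Hilden theorem \cite[Section 9.4]{FM}. This is case (2); compare \cite{CL2}.

In all other cases $K_X+L$ is globally generated and maps $X$ onto a surface \cite{SV}. So $(K_X+L)^2\ge\max(1,g-2)$. Suppose that $g\le4$. Then $L|_C$ is nonspecial, so $L^2\ge g+14$. The Hodge inequality
\[
(K_X+L)^2\,L^2\le(2g-2)^2
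\]
forces $g=4$ and equality. Thus $L=3(K_X+L)$ and $(K_X+L)^2=2$, which means that $(X,L)=(\P^1\times\P^1,\cO(3,3))$. Here $r=1$, and $\Gamma=\Mod(C)$ by \cite[Theorem 1]{CL1}.

Finally, let $g\ge5$. If \eqref{eq:hyp} fails, apply Proposition \ref{prop:pencil}. If it holds, apply Proposition \ref{prop:general} and Lemma \ref{lem:pencil}. In either case the hypotheses of Proposition \ref{prop:criterion} are satisfied, and $\Gamma_L=\Mod(C)[\phi]$. \qed

\end{document}
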